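\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Low}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\title{An explicit near-linear bound and a square-root law\\ for the expected number of $k$-sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$k$-edge} of a planar point set is a pair of its points whose line has exactly $k$ of the points on one side. Let $E_P(k,n)$ be the expected number of $k$-edges of $n$ independent points from a distribution $P$ that vanishes on lines. Leroux and Rademacher proved that $E_P(k,n)=O(n(k+1)^{1/4})$. We replace the exponent $1/4$ by $O((\log^*k)^{-1/8})$. The bound holds for every point set in general position, so it gives an explicit rate in the bound $nk^{o(1)}$ recently announced by Gu.

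We also determine the worst case over all distributions in terms of the halving line problem. If $\eta(x)$ is the largest number of halving edges per point in a set of at most $x$ points, then $\sup_PE_P(k,n)=n\,\eta(\sqrt k)^{1+o(1)}$.
\end{abstract}

\section{Introduction}

Consider $n$ points in the plane in general position, meaning that no three are collinear. Two of them form a \emph{$k$-edge} if one of the open halfplanes bounded by their line contains exactly $k$ of the points. For $k=(n-2)/2$ such a pair is a \emph{halving edge}, and $h(n)$ denotes the largest possible number of these. Maximizing the number of $k$-edges is equivalent, up to constant factors, to maximizing the number of \emph{$k$-sets}, the $k$-element subsets cut off by a line \cite{Wagner}.

Lov\'asz \cite{Lovasz} proved $h(n)=O(n^{3/2})$, and Erd\H{o}s, Lov\'asz, Simmons and Straus \cite{ELSS} conjectured that $h(n)=n^{1+o(1)}$. T\'oth \cite{Toth} constructed sets with $ne^{\Omega(\sqrt{\log k})}$ $k$-edges. Dey's upper bound $O(n(k+1)^{1/3})$ \cite{Dey} stood until 2026, when a preprint of OpenAI \cite{OpenAI} lowered the exponent by an unspecified constant. Gu \cite{Gu} then announced the bound $O_\delta(nk^\delta)$ for every $\delta>0$. We know that preprint only through the accounts in \cite{CQW,HL}, which state no dependence of the constant on $\delta$, and we do not use it. Holmsen and Lee \cite{HL} showed that no near-linear bound holds for pseudolines.

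B\'ar\'any and Steiger \cite{BS} introduced the probabilistic problem. Throughout, a \emph{distribution} is a Borel probability measure $P$ on $\mathbb R^2$ that gives measure zero to every line, and $E_P(k,n)$ is the expected number of $k$-edges of $n$ independent points from $P$. They proved linear bounds for special distributions and gave a superlinear example. Leroux and Rademacher \cite{LR} showed that $E_P(k,n)\le10n(k+1)^{1/4}$ for all $P$. Wagner \cite[Section 4.2]{Wagner} suggested that the probabilistic and deterministic problems might be essentially the same.

\section*{Main results}
\begin{itemize}
\item \textbf{An explicit near-linear bound.} The exponent of $k$ can be taken to be $O((\log^*k)^{-1/8})$, for every distribution and even for every point set (Theorem~\ref{thm:main}).
\item \textbf{The worst distribution.} The probabilistic problem for $k$-edges is equivalent to the deterministic problem for about $\sqrt k$ points (Theorem~\ref{thm:sqrt}).
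\end{itemize}

Logarithms are to base 2, and $\log^*x$ is the number of logarithms needed to bring $x$ down to at most 1. The letters $c,C$ and all implied constants are positive and absolute.

\subsection{An explicit near-linear bound}

\begin{theorem}\label{thm:main}
Let $2\le k\le(n-2)/2$. Every set of $n$ points in general position in the plane has at most
\[
Cn\,k^{C(\log^*k)^{-1/8}}
\]
$k$-edges. In particular, the same bound holds for $E_P(k,n)$, for every distribution $P$.
\end{theorem}

We work with bands of consecutive levels in the dual line arrangement (Section~\ref{sec:bands}) and lower the exponent repeatedly. If an exponent cannot be lowered, then a nearly extremal band contains a deep and very regular tree of nested boxes, in which a typical line belongs to many leaves (Section~\ref{sec:tree}). An entropy argument bounds the depth of such a tree (Section~\ref{sec:entropy}).

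We use Lov\'asz's lemma \cite{Lovasz} and the concave chains of \cite{AACS,Dey}. The comparison of a band with a wider band is in the spirit of Chan \cite{Chan}. The entropy argument is inspired by work on projections of fractal measures by Hochman \cite{Hochman}, Orponen \cite{Orponen} and especially Wu \cite{Wu}. From there comes the idea that comparing two nearby projections forces a measure to be uniform at many scales. We prove the quantitative statement that we need.

\subsection{The worst distribution}

For $x\ge2$ let $\eta(x)=\max\{h(r)/r: 2\le r\le x,\ r\text{ even}\}$. This tends to infinity \cite{ELSS,Toth}.

\begin{theorem}\label{thm:sqrt}
As $k\to\infty$, uniformly in $n\ge2k+2$,
\[
c\,n\,\eta(\sqrt k)\ \le\ \sup_PE_P(k,n)\ \le\ n\,\eta(\sqrt k)^{1+o(1)}.
\]
\end{theorem}

Bounding the expectation by the worst point set gives only $O(n\,\eta(Ck))$. Theorem~\ref{thm:sqrt}, proved in Section~\ref{sec:sqrt}, shows that randomness replaces $k$ by $\sqrt k$ and gains nothing more. This makes Wagner's suggestion precise.

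\section{Bands of levels}\label{sec:bands}

We identify the point $(a,b)$ with the line, or affine function, $t\mapsto at+b$, and we call $t$ \emph{time}. After a small perturbation, all our arrangements have no parallel lines, no three concurrent lines, and no two vertices at the same time. When we cut time into intervals, we never cut at a vertex.

The \emph{rank} of a vertex is the number of lines strictly below it. The $k$-edges correspond to the vertices of ranks $k$ and $n-2-k$, and by reflection it suffices to count the first kind. A \emph{$w$-band} is the set of vertices with rank in $[k,k+w)$, for integers $k$ and $w\ge1$. Define the nondecreasing functions
\[
F(M)=\sup\Bigl\{\frac{|V|}{nw}:|V|\le Mw^2\Bigr\},\qquad
G(r)=\sup\Bigl\{\frac{|V|}{nw}:n\le rw\Bigr\},
\]
where $V$ ranges over subsets of $w$-bands in arrangements of $n$ lines, for all $n$ and $w$. Since $|V|\le n^2$, we have $F(M)\le\sqrt M$ and $G(r)\le F(r^2)$. Most of the paper is devoted to the following bound.

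\begin{theorem}\label{thm:F}
$F(M)\le M^{C(\log^*M)^{-1/8}}$ for all $M\ge2$.
\end{theorem}

At each time, number the \emph{positions} of the lines $1,\dots,n$ from below. A vertex of rank $j$ exchanges positions $j+1$ and $j+2$. Let $\Low_k(t)$ be the set of the $k$ lowest lines. A line \emph{visits} the band $[k,k+w)$ during an interval if at some moment its position is in $[k+1,k+w+1]$. Every other line stays below or stays above the band. So the vertices of the band in this interval lie in a $w$-band of the visiting lines.

\begin{lemma}\label{lem:visits}
Fix $x$ intervals with disjoint interiors. There are $O(nF(x))$ pairs (line, interval) such that the line enters or leaves $\Low_k$ during the interval. There are at most $x(w+1)+O(nF(x))$ pairs such that the line visits a given $w$-band during the interval.
\end{lemma}
\begin{proof}
Let $A$ count the pairs of the first kind. There are at least $A/2$ vertices of rank $k-1$. If $A<4x$, taking $\lceil A/4\rceil$ of them gives $A\le4nF(x)$. Otherwise put $u=\lfloor A/4x\rfloor$. In each interval, all but $2u$ of the counted lines start outside the positions $(k-u,k+u]$, and so pass through at least $u$ vertices with rank in $[k-u,k+u)$. This band therefore has at least $u(A-2ux)/2\ge u^2x$ vertices. Taking $u^2x$ of them gives $ux\le2nF(x)$, and $A\le8ux$. For the second claim apply the first to $\Low_k$ and $\Low_{k+w+1}$.
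\end{proof}

\begin{lemma}\label{lem:steep}
Let $V$ be a set of vertices, and let $\rho$ be an integer step function of total variation $\phi$ with no jump at a time of $V$. If every $(t,y)\in V$ has rank in $[\rho(t),\rho(t)+w)$, then adding $\phi$ lines puts $V$ in a $w$-band.
\end{lemma}
\begin{proof}
For each unit jump of $\rho$, add a nearly vertical line at the time of the jump. Take it increasing for an upward jump and decreasing for a downward jump.
\end{proof}

\begin{lemma}\label{lem:shallow}
A $w$-band with ranks in $[0,K]$, where $1\le K\le n$, has $O(nw\,G(CK/w))$ vertices.
\end{lemma}
\begin{proof}
There are $O(nK)$ vertices of rank at most $2K$ \cite{AG}. Cut time into $O(n/K)$ intervals, each with at most $K^2$ of them. A line that visits the band during an interval either starts in a position at most $2K+2$ or passes through $K$ of these vertices. So each interval has $O(K)$ visiting lines and contributes $O(Kw\,G(CK/w))$ vertices.
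\end{proof}

\section{From large bands to box trees}\label{sec:tree}

In this section and the next we fix $0<\eps\le1/2$ and $M_0$ such that $F(M)\le M^\eps$ for all $M\ge M_0$. We put $\delta=\eps^3/8$ and $m=2^g$, where $g$ is the least integer with $m\ge M_0^2$ and $g\ge C_0\eps^{-20}$. Here $C_0$ is a sufficiently large absolute constant. In particular, every factor $2^{O(g^{5/6})}$ below is less than $m^{\delta/2}$.

\subsection{Box trees}

For a compact interval $I$ and an affine function $\ell$ of slope $a$, put
\[
\|\ell\|_I=\max\bigl\{|a|,\ \max\nolimits_I|\ell|/|I|\bigr\}.
\]
If $I'\subset I$, then $\|\ell\|_I\le\|\ell\|_{I'}$. A \emph{box} is a triple $(I,\ell,\sigma)$ with $\sigma>0$. We identify it with the set of lines $B=\{p:\|p-\ell\|_I\le\sigma\}$, and write $\frac12B$ for $(I,\ell,\sigma/2)$.

\begin{definition}
A \emph{box tree} of depth $J$ is a complete $(m/4)$-ary tree of depth $J$ with a box $B_v=(I_v,\ell_v,\sigma_v)$ at every node. With $\tau_v=|I_v|$, the children $v'$ of each node $v$ satisfy the following.
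\begin{enumerate}
\item[(T1)] The intervals $I_{v'}\subset I_v$ have disjoint interiors, $\tau_{v'}\le16\tau_v/m$, and $I_{v'}$ is at distance at least $\tau_{v'}$ from the endpoints of $I_v$.
\item[(T2)] $B_{v'}\subset\frac12B_v$ and $\sigma_{v'}\le m^{-\eps/2}\sigma_v$.
\item[(T3)] The children are matched in pairs. Each pair $\{v',v''\}$ has a \emph{gap} $\lambda\ge\max\{\sigma_{v'},\sigma_{v''}\}$ such that all lines $p'\in B_{v'}$ and $p''\in B_{v''}$, with slopes $a'$ and $a''$, satisfy
\[
\lambda/2\le|a'-a''|\le\|p'-p''\|_{I_v}\le2\lambda .
\]
\end{enumerate}
\end{definition}

We write $\HH$, $\II$ and $\KL$ for entropy, mutual information and relative entropy. Let $Z$ be a uniformly random leaf and $Z_d$ its ancestor at depth $d$. A \emph{passenger} is a finitely valued random line $p$, coupled with $Z$, such that $p\in B_Z$. Let $\gamma(J)\in[0,1]$ be the supremum of $\HH(Z\mid p)/(Jg)$ over all box trees of depth $J$ and their passengers.

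\begin{proposition}\label{prop:tree}
If $M\ge m^g$ and $F(M)>M^{\eps-\eps^5/100}$, then $\gamma(J)\ge\eps/2$ for some $J\ge\frac12\log_mM$.
\end{proposition}

The main obstacle to (T1) and (T3) is that times or slopes might form long geometric sequences. The next lemma is used to exclude both possibilities.

\subsection{Slopes of different orders of magnitude}

\begin{lemma}\label{lem:scales}
Let $N\ge1$, and let $X\subset\mathbb R^2$ have at most $2^N$ points. There are $D=2^{O(N^{2/3})}$ and sets $R(x)\subset(0,\infty)$ of size at most $D$, for $x\in X$, with the following property. Suppose that $0<\lambda\le\lambda'$, that any two points of $Q\subset X$ span a slope with absolute value in $[\lambda,\lambda']$, and that $R(x)\cap[\lambda/2,2\lambda']=\emptyset$ for all $x\in Q$. Then $|Q|\le D$.
\end{lemma}
\begin{proof}
Put $T=2^{N^{2/3}}$. For $j=1,2$ let $n_j(x,r)$ count the $x'\in X$ with $|x'_j-x_j|\le r/4$. Say that $x$ \emph{owns} $r\in2^{\mathbb Z}$ in coordinate $j$ if $n_j(x,16r)>(1+1/T)n_j(x,r)$. The product of the ratios $n_j(x,16r)/n_j(x,r)$ over all $r$ is at most $2^{4N}$. So $x$ owns at most $4NT$ values in each coordinate.

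For $x,x'$ that differ in both coordinates, define $r_j\in2^{\mathbb Z}$ by $r_j\le|x_j-x_j'|<2r_j$. Call $r_2/r_1$ their \emph{ratio}. It is within a factor 2 of their absolute slope. We have $n_j(x,r_j)+n_j(x',r_j)\le n_j(x,16r_j)$. Hence, if $x$ does not own $r_j$, then $n_j(x',r_j)\le n_j(x,r_j)/T$. In particular, at least one of $x,x'$ owns $r_j$.

Draw an arc $x\to x'$ if $x'$ does not own $r_1$ and $x$ does not own $r_2$. Give it the color
\[
\bigl(\lfloor\log_Tn_1(x,r_1)\rfloor,\ \lfloor\log_Tn_2(x',r_2)\rfloor\bigr).
\]
There are at most $(N^{1/3}+1)^2$ colors. Suppose that $x\to x'$ and $x'\to x''$ have the same color, with scales $r_j$ and $r_j'$. If $r_1'\ge r_1$, then $n_1(x',r_1')\ge Tn_1(x,r_1)$. If $r_2'\le r_2$, then $n_2(x'',r_2')\le n_2(x',r_2)/T$. Both contradict the equality of colors, so $r_2'/r_1'>r_2/r_1$. Thus, at each point and in each color, all incoming ratios are smaller than all outgoing ratios.

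Let $R(x)$ consist of the largest incoming ratio of each color, and of all $r_2/r_1$ with $r_j$ owned by $x$ in coordinate $j$. In a pair from $Q$, neither point owns both scales, so the pair is joined by an arc. No directed path of two arcs in $Q$ is monochromatic, since otherwise its middle point $x$ would have an element of $R(x)$ between the two ratios. So distinct points of $Q$ have distinct sets of outgoing colors within $Q$, and $|Q|\le2^{(N^{1/3}+1)^2}$.
\end{proof}

\subsection{Concave chains}\label{sec:chains}

Fix an arrangement of $n\ge mw$ lines, a band $[k,k+w)$ with $k\ge0$, and times $t_0<\dots<t_m$. Put $\vartheta=\lceil nm^{\eps-\delta-1}\rceil\ge w$. Choose points $q_i=(t_i,y_i)$ above the lines of $\Low_k(t_i)$ and below all other lines. \emph{Step} $i$ is the interval $[t_{i-1},t_i]$. Its \emph{outgoing} lines are those of $\Low_k(t_{i-1})\setminus\Low_k(t_i)$, and its \emph{incoming} lines are those of $\Low_k(t_i)\setminus\Low_k(t_{i-1})$. Each outgoing line crosses each incoming line from below during the step.

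Put a token on every line of $\Low_k(t_0)$. In each step, the $j$th \emph{move} takes a token from the outgoing line with the $j$th largest slope to the incoming line with the $j$th smallest slope. The closed interval between these slopes is the \emph{span} of the move. Tokens always occupy distinct lines, and the spans of one token have disjoint interiors. Summing over moves gives the following fact.
\begin{itemize}
\item[$(*)$] If a token is on $p$ at time $t_i$ and, after at least one move, on $p'$ at time $t_{i'}$, then $p-p'$ has positive slope and a zero in $[t_i,t_{i'}]$.
\end{itemize}
A step is \emph{thick} if it has at least $10\vartheta$ moves. Its first $\vartheta$ moves are then \emph{principal}, and the span of the $\vartheta$th move is its \emph{core}. These notions are symmetric under $t\mapsto-t$.

If $\alpha$ is not a slope, the number of lines of $\Low_k(t)$ with slope above $\alpha$ is nonincreasing in $t$. This is a form of Lov\'asz's lemma. Its decrease over a step is the \emph{flux} at $\alpha$. The flux is less than $\vartheta$ outside the core of a thick step, and less than $10\vartheta$ everywhere in any other step.

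\begin{lemma}\label{lem:narrow}
Let $S$ be the span of a principal move in a step $I$. Any two lines $p,p'$ that have slopes in $S$ and visit the band during $I$ satisfy $\|p-p'\|_I\le4|S|$.
\end{lemma}
\begin{proof}
Consider only the lines with slopes in $S$, and compute positions among them. The number of them in $\Low_k(t)$ has total variation less than $2\vartheta$ on $I$. Let $\rho_0$ be its minimum and put $\Pi=(\rho_0,\rho_0+3\vartheta]$. Every visiting line takes a position in $\Pi$. At least $9\vartheta$ of our lines are outgoing, and at most $6\vartheta$ start or end in $\Pi$. So some outgoing line $p_0$ starts below $\Pi$ and ends above it.

For $r\in\Pi$, the height of the $r$th lowest line is a continuous function with slopes in $S$. It meets $p_0$, so it stays within $|S||I|$ of $p_0$ on $I$. Each of $p,p'$ meets one of these functions, and so stays within $2|S||I|$ of $p_0$.
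\end{proof}

Call $I'\subset I$ \emph{marginal} in $I$ if its distance from an endpoint of $I$ is less than $4|I'|$.

\begin{lemma}\label{lem:marginal}
Let an interval $I$ be divided into blocks of consecutive steps, and suppose that $n'$ lines are outgoing in some step of $I$. There are at most $2^{O(g^{5/6})}n'$ pairs (token, marginal block) such that the token moves in the block.
\end{lemma}
\begin{proof}
At most $n'$ tokens move in $I$. By symmetry we consider the blocks that are marginal at the left endpoint, which we take to be time 0. We may ignore the first block. The others have the form $[s,s']$ with $s'\ge5s/4>0$. Together with the gaps between them they form a sequence of at most $m$ intervals, of which any $[\lambda/2,2\lambda]$ meets $O(1)$.

The lines split $\{q_0,\dots,q_m\}$ in $O(m^2)$ ways. Choose one representative line for each way, and apply Lemma~\ref{lem:scales} to the corresponding points $(a,b)$. This gives $D=2^{O(g^{2/3})}$. A line and its representative are outgoing or incoming in the same steps, so $(*)$ also holds for representatives. Lines that cross at time $t$ correspond to points that span slope $-t$.

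Put $u=\lceil2^{g^{5/6}}\rceil$, and divide the sequence into nested \emph{$s$-groups} of $u^s$ intervals, the last possibly shorter. Let $A_s$ count the pairs (token, $s$-group) with a move. For each such pair, mark the line that the token occupies at the start of the group. The lines marked by one token in an $(s+1)$-group $[\lambda,\lambda']$ have distinct representatives, which cross pairwise in $[\lambda,\lambda']$. So for all but $D$ of them, the set $R(x)$ meets $[\lambda/2,2\lambda']$. For a given line this happens in $O(D)$ of the $(s+1)$-groups, and the line is marked at most $u$ times in each. Hence
\[
A_s\le DA_{s+1}+O(Dun').
\]
Since $A_s\le n'$ for $s=\lceil g^{1/6}\rceil$, we get $A_0\le2^{O(g^{5/6})}n'$.
\end{proof}

\begin{lemma}\label{lem:link}
Among any $m/4$ thick steps there are two in which one token makes principal moves whose spans $S,S'$ are at distance at least $100\max\{|S|,|S'|\}$.
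\end{lemma}
\begin{proof}
Suppose not. From now on consider only the principal moves in the given steps. There are at least $nm^{\eps-\delta}/4$ of them. For each token that makes one, discard the move with the shortest span, and let $\alpha$ be an endpoint of the core of that step. Every other span $[a^-,a^+]$ of the token lies on one side of $\alpha$, at distance at most $101(a^+-a^-)$. By symmetry it suffices to count those with $a^-\ge\alpha$. They satisfy $a^+-\alpha\ge\frac{102}{101}(a^--\alpha)$.

Number the endpoints of all cores increasingly by integers in $[1,2m]$. The \emph{center} $\beta$ of a move is the endpoint in $[\alpha,a^+)$ whose number is divisible by the highest power of 2. Given that power, either of $\alpha$ and $a^+$ determines $\beta$. So each token and each outgoing line has at most $g+2$ centers. Along the moves of one token with one center, $a^+-\beta$ decreases by a factor of at least $102/101$ each time.

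Group the steps into blocks of $m_1$ steps and superblocks of $m_2$ steps, where $m_1$ and $m_2$ are powers of 2 within a factor 2 of $m^{\eps^2/4}$ and $m^{\eps/2}$. Discard the moves in blocks that are marginal in their superblock. By Lemmas~\ref{lem:visits} and~\ref{lem:marginal}, their number is at most
\begin{equation}\label{eq:l1}
2^{O(g^{5/6})}\,m_1\,n(m/m_2)^\eps .
\end{equation}
A \emph{piece} consists of the remaining moves with a given token, block and center. By Lemma~\ref{lem:visits} there are $O(gn(m/m_1)^\eps)$ pieces. Discard the last move of each.

Consider a piece that is still nonempty, with block $I'$ and center $\beta$. Suppose its last remaining move goes from $p'$ to $p''$ in step $i$. The slope of $p''$ exceeds $\beta$, because of the discarded move. By $(*)$, the outgoing line $p$ of any remaining move of the piece satisfies $p''(t_i)<y_i<p'(t_i)\le p(t_i)$, and $p$ crosses $p''$ in $I'$. If $a^+$ is the slope of $p$, it follows that
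\begin{equation}\label{eq:near}
|p(t_i)-y_i|\le(a^+-\beta)|I'| .
\end{equation}
Attach the point $x=(t_i,y_i-\beta t_i)$ to the piece. For each $\beta$, apply Lemma~\ref{lem:scales} to the $m+1$ points of this form, with $D=2^{O(g^{2/3})}$. Discard a move if $R(x)$ meets $[(a^+-\beta)/4,4(a^+-\beta)]$. This affects $O(D)$ moves per piece. So the number of moves discarded from pieces is
\begin{equation}\label{eq:l2}
O\bigl(Dgn(m/m_1)^\eps\bigr).
\end{equation}

Now fix an outgoing line $p$ and a center $\beta$. If two of its surviving moves lie in blocks $I',I''$ of different superblocks, their attached points are at least $4|I'|+4|I''|$ apart in time. By \eqref{eq:near}, these points span a slope within a factor 2 of $a^+-\beta$. Lemma~\ref{lem:scales} shows that at most $D$ superblocks occur. So $O(ngDm_2)$ moves survive. Adding \eqref{eq:l1} and \eqref{eq:l2}, there were at most $2^{O(g^{5/6})}nm^{\eps-2\delta}$ moves in all, a contradiction.
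\end{proof}

\subsection{Proof of Proposition \ref{prop:tree}}

Fix $w$. The \emph{lines of} a set $V$ of vertices are the lines through its elements. A box $(I,\ell,\sigma)$ \emph{encloses} $V$ if $I$ contains the times of $V$ and $\|p-\ell\|_I\le0.4\sigma$ for all lines $p$ of $V$. Call $V$ \emph{$J$-rich} if every enclosing box is the root of a box tree of depth $J$ in which every leaf box contains at least $w$ lines of $V$. Supersets of $J$-rich sets are $J$-rich, and any $w^2$ vertices form a $0$-rich set.

Define $\eps'$ by $m^{(1+\delta)\eps'}=C_1m^\eps$, with $C_1$ a large constant. Let $V$ lie in a $w$-band of $n$ lines, with $|V|\le Mw^2$ and $M\ge1$. We prove by induction on $|V|$ that
\begin{equation}\label{eq:rich}
V\text{ is not $J$-rich}\quad\Longrightarrow\quad \frac{|V|}{nw}\le\Theta(M,J):=m\,M^{\eps'}m^{\delta\eps'J}.
\end{equation}
If $|V|<m^2w^2$, this follows from $n\ge\sqrt{|V|}$. Otherwise $J\ge1$, $M\ge m^2$ and $n\ge mw$. Choose $t_0<\dots<t_m$ within the time range of $V$ so that every step contains $\lfloor(|V|-2)/m\rfloor$ vertices of $V$, and use the notions of Section~\ref{sec:chains}. The \emph{core part} of a thick step consists of its vertices in $V$ with both slopes in the core. Other steps have empty core part.

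\emph{Irregular steps.} Let $S_V$ be the range of slopes of the lines of $V$. Call a thick step \emph{irregular} if one of the following holds:
\begin{itemize}
\item it is longer than $16(t_m-t_0)/m$;
\item it is marginal in $[t_0,t_m]$;
\item its core meets $S_V$ and is longer than $m^{-\eps/2}|S_V|/10$.
\end{itemize}
At most $m/16$ steps are of the first kind. At most $2^{O(g^{5/6})}n/\vartheta$ are of the second kind, by Lemma~\ref{lem:marginal}. A real number lies in at most two spans of each token, and hence in at most $2n/\vartheta$ cores. Applying this at the endpoints of $S_V$ and integrating over $S_V$, we find $O(m^{\eps/2}n/\vartheta)$ steps of the third kind. As $n/\vartheta\le m^{1-\eps+\delta}$, at most $m/8$ steps are irregular.

\emph{Many rich core parts would make $V$ rich.} Suppose that $5m/8$ steps have a $(J-1)$-rich core part. They are thick, and at least $m/2$ of them are not irregular. Repeated use of Lemma~\ref{lem:link} gives $m/8$ disjoint pairs among the latter. To each chosen step $I'$, with core $S$, assign the box $(I',\ell',10|S|)$, where $\ell'$ is the outgoing line of its $\vartheta$th move. Outgoing lines visit the band, so by Lemma~\ref{lem:narrow} this box encloses the core part. It is therefore the root of a suitable tree of depth $J-1$.

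Make these boxes the children of any box $(I,\ell,\sigma)$ enclosing $V$. The steps are not irregular, which gives (T1) and $10|S|\le m^{-\eps/2}\sigma$. Each child box contains a line of $V$, so (T2) follows. For (T3), let $\lambda$ be the distance between the two spans given by Lemma~\ref{lem:link}, and let $p_1,p_2$ be the outgoing lines of those moves. By $(*)$, the norm $\|p_1-p_2\|_I$ equals the difference of their slopes, which lies in $[\lambda,1.01\lambda]$. By Lemma~\ref{lem:narrow}, the two child boxes lie within $0.14\lambda$ of $p_1$ and $p_2$, respectively, in $\|\cdot\|_I$. This proves (T3). So $V$ is $J$-rich, contrary to assumption.

\emph{Splitting.} Hence at least $3m/8$ steps, containing at least $|V|/4$ vertices of $V$, have a core part that is not $(J-1)$-rich. In each of these steps, cut the slope axis just outside both ends of the core, if there is one. Make $O(m^\delta)$ further cuts outside the core, greedily, so that every other slope interval contains both slopes of at most $m^{-1-\delta}|V|$ vertices of $V$ in the step. The vertices with both slopes in one interval form a \emph{part}. Every cut has flux at most $10\vartheta$.

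For $k<k'\le k+w$, the numbers of lines with slope above a cut in $\Low_{k'}(t)$ and in $\Low_k(t)$ differ by an amount in $[0,w]$. So at most $w(10\vartheta+w)$ vertices of the band in the step have slopes on opposite sides of the cut. Altogether, $O(m^{1+\delta}w\vartheta)=O(m^\eps nw)$ vertices of these steps belong to no part.

For a part, take the lines with slopes in its interval that visit the band during its step. Let $\rho(t)$ count those in $\Low_k(t)$. Then $\rho$ has total variation at most $20\vartheta$ in the step, and the vertices of the part have ranks in $[\rho(t),\rho(t)+w)$ among these lines. By Lemmas~\ref{lem:steep} and~\ref{lem:visits}, the parts lie in $w$-bands of arrangements with a total of
\[
m(w+1)+O(m^\eps n)+O(m^{1+\delta}\vartheta)=O(m^\eps n)
\]
lines. The induction hypothesis applies to core parts with the bound $\Theta(M/m,J-1)$, and to the other parts with $\Theta(M/m^{1+\delta},J)$. Both bounds equal $\Theta(M,J)/(C_1m^\eps)$ and are at least 1. Summing over the parts proves \eqref{eq:rich} if $C_1$ is large.

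\emph{Conclusion.} Let $M$ be as in the proposition. Take $V$ with $|V|\le Mw^2$ and $|V|/(nw)>M^{\eps-\eps^5/100}$, so that $n/w\le M^{1-0.99\eps}$. For $J=\lceil(1-\eps/4)\log_mM\rceil$ we have
\[
\Theta(M,J)\le M^{\eps-\delta\eps\eps'/4+O(1/g)}\le M^{\eps-\eps^5/100}.
\]
So $V$ is $J$-rich. In the resulting tree, let $p$ be uniform among $w$ lines of $V$ in $B_Z$. Then
\[
\HH(Z\mid p)\ge J(g-2)+\log w-\log n\ge Jg\Bigl(1-\frac2g-\frac{1-0.99\eps}{1-\eps/4}\Bigr)\ge\frac{\eps Jg}2 ,
\]
which proves the proposition.\qed

\section{Bounding the depth of a box tree via entropy}\label{sec:entropy}

\begin{proposition}\label{prop:drop}
Let $J_0\ge1$, $L=\lceil100J_0/\eps\rceil$ and $J=J_0m^{30L}$. Then
\[
\gamma(J)\le\max\{\eps/3,\ \gamma(J_0)-c\eps^4\}.
\]
\end{proposition}

A passenger that is shared by two subtrees can be observed at two different times. We show that this forces its height to be almost uniformly distributed at many scales. But the heights $\sigma_v\tau_v$ of the boxes shrink faster than the tree branches. So some of that entropy must carry information about much earlier branchings. Rounding the passenger erases this information and produces better passengers for subtrees of depth $J_0$.

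\subsection{Two projections of a planar measure}

Put $W=m^L$, $R=W^{15}$, and $[u]_x=\lfloor m^xu\rfloor$ for $x\in\mathbb Z$. Let $\xi$ have density $\frac12e^{-|s|}$ and be independent of everything else. Characteristic functions show that, for $\lambda\ge1$, the variable $\lambda\xi$ has the law of $\xi+\xi'$. Here $\xi'$ is independent of $\xi$, equals 0 with probability $\lambda^{-2}$, and otherwise has the law of $\lambda\xi$.

For finitely valued real random variables $a$ and $U$, define
\[
\kappa(U,\lambda)=\sum_{x\in\mathbb Z}\HH\bigl([a]_{x+5L}\bigm|[a]_x,\ U+\lambda m^{-x}\xi\bigr).
\]
Only finitely many terms are nonzero. We write $\kappa(U,\lambda\mid\Lambda)$ for the same quantity under the conditional law given a discrete variable $\Lambda$. It is a function of $\Lambda$. We need three properties.
\begin{enumerate}
\item[(K1)] $0\le\kappa(U,\lambda)\le5L\,\HH(a)$, and $\kappa$ is nondecreasing in $\lambda$.
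\item[(K2)] $\kappa(U+sa,\lambda)\le e^{|s|/\lambda}\kappa(U,\lambda)$ for every real $s$.
\item[(K3)] $0\le\kappa(U,\lambda)-\E\,\kappa(U,\lambda\mid\Lambda)\le5L\,\HH(\Lambda)$.
\end{enumerate}
Property (K1) follows from the chain rule and data processing. For (K2), given $[a]_x$, the variable $sa$ is within $|s|m^{-x}$ of a constant. A shift of this size changes the density of the noise by a factor of at most $e^{|s|/\lambda}$. The claim follows because conditional entropy is the least expected logarithmic loss of a predictor, and this loss is nonnegative. For (K3), the quantity $h_x=\HH(\Lambda\mid[a]_x,U+\lambda m^{-x}\xi)$ is nonincreasing in $x$, and the $x$th term of the difference is a mutual information bounded by $h_x-h_{x+5L}$.

Let $(a,b)$ be a finitely valued random point. Its \emph{cell} $Q_x$ at scale $x$ is the rectangle specified by $[a]_x$ and $[b]_{x-L}$. A cell $Q$ of scale $x$ is \emph{smooth} if $\HH([b]_x\mid Q_x=Q)\ge Lg-5$.

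\begin{lemma}\label{lem:smooth}
Let $\Delta=2e^{1/R}\kappa(b,R)-\kappa(b,1)-\kappa(a+b,1)$. One can assign a number $\alpha(Q)$ to every cell so that
\[
\sum_x\pr\bigl(Q_x\text{ is not smooth and }|a-\alpha(Q_x)|\ge m^{-x-3}\bigr)=O\bigl(W^{-2}L\,\HH(a)+W^{13}\Delta\bigr).
\]
\end{lemma}
\begin{proof}
Fix $x$ and condition on $[a]_x$. By scaling and translating, assume that $x=0$ and $a\in[0,1)$. Put $\omega=W^{-5}$, $A=\lfloor a/\omega\rfloor$, $U_0=b$, $U_1=a+b$ and $Y_i=U_i+\xi$. Let $\pi^i(y)$ be the law of $A$ given $Y_i=y$, and let $\bar\pi(y)$ be its law given $U_0+R\xi=y$. Decompose $R\xi$ as $\xi+\xi'$. Since $|U_1-U_0|\le1$, the argument for (K2) gives
\begin{equation}\label{eq:kl}
\sum_{i=0,1}\E\,\KL\bigl(\pi^i(Y_i)\,\|\,\bar\pi(Y_i+\xi')\bigr)\le\Delta':=2e^{1/R}\HH(A\mid U_0+R\xi)-\sum_{i=0,1}\HH(A\mid Y_i).
\end{equation}

A cell is now an interval $Q$ of length $W$ on the $b$-axis. Let $Q^*$ be the concentric interval of length $3W$. For $y\in Q^*$, the variable $y+\xi'$ has density at least $c/R$ on the interval of length $R$ concentric with $Q$. By averaging over that interval in \eqref{eq:kl}, we can choose for each $Q$ a single law $\pi=\bar\pi(y')$ so that the numbers
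\[
\Delta_Q=\sum_{i=0,1}\E\bigl[\one_{Y_i\in Q^*}\KL(\pi^i(Y_i)\,\|\,\pi)\bigr]
\quad\text{satisfy}\quad\sum_Q\Delta_Q=O(\Delta').
\]
Fix $Q$. Let $j_0$ maximize $\pi_j$, and set $\alpha(Q)=j_0\omega$. Put $\mu=\pr(Y_0\in Q^*)$, so that $\pr(Y_1\in Q^*)\le3\mu$. For $j$ in the support of $A$, put $e_j=\omega\mu+\Delta_Q/(\omega\pi_j)$. We have $|s-s'|\le\omega s'+2\omega^{-1}(\sqrt s-\sqrt{s'})^2$ for $s,s'\ge0$, and relative entropy dominates the sum of squared differences of square roots. Hence
\begin{equation}\label{eq:l1bound}
\E\bigl[\one_{Y_i\in Q^*}|\pi^i_j(Y_i)-\pi_j|\bigr]=O(\pi_je_j).
\end{equation}

Fix a $C^2$ function $\varphi$ with $\one_{[-2,2]}\le\varphi\le\one_{[-3,3]}$. It satisfies $\varphi(s)=\E(\varphi-\varphi'')(s+\xi)$. So for $y$ within distance 10 of $Q$, \eqref{eq:l1bound} implies
\begin{equation}\label{eq:test}
\E[\one_{A=j}\,\varphi(U_i-y)]=\pi_j\,\E\varphi(U_i-y)+O(\pi_je_j).
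\end{equation}
On the event $A=j$ we have $U_1=U_0+j\omega+O(\omega)$. Moreover, by \eqref{eq:l1bound},
\[
\omega\,\pr(A=j,U_0\in Q^*)=O\bigl(\omega\,\pr(A=j,Y_0\in Q^*)\bigr)=O(\pi_je_j).
\]
Put $u(y)=\E\varphi(U_0-y)$. Comparing \eqref{eq:test} for $i=0$ and $i=1$ gives, for $y$ within distance 5 of $Q$,
\[
\E\varphi(U_1-y)=u(y-j\omega)+O(e_j).
\]
The left side does not depend on $j$, and $e_{j_0}\le e_j$. So $u(y+d)=u(y)+O(e_j)$ for $y\in Q$, where $d=|j-j_0|\omega$.

Suppose that $Q$ is not smooth and that class $j$ contains a value $a$ with $|a-\alpha(Q)|\ge m^{-3}$. Then $m^{-3}/2\le d\le1$. On a maximal progression of difference $d$ in $Q$, the function $u$ oscillates by $O(Wm^3e_j)=O(W^2e_j)$. Let $u_0$ be its maximum there. Every unit interval in $Q$ has probability at most $u_0$. If $u\ge u_0/2$ on the whole progression, then $Q$ has probability at least $Wu_0/20$, which makes $Q$ smooth. Therefore $u_0=O(W^2e_j)$, and \eqref{eq:test} gives $\pr(A=j,\,b\in Q)=O(W^3\pi_je_j)$.

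Sum over these classes $j\ne j_0$. There are at most $1/\omega$ of them, so $Q$ contributes
\[
O\bigl(W^3\omega(1-\pi_{j_0})\mu+W^3\omega^{-2}\Delta_Q\bigr).
\]
By \eqref{eq:l1bound}, $(1-\pi_{j_0})\mu\le2\pr(A\ne j_0,Y_0\in Q^*)+O(\omega^{-2}\Delta_Q)$. Since $\pi_j\le1/2$ for $j\ne j_0$,
\[
\pr(A\ne j_0,Y_0\in Q^*)\le\E\bigl[\one_{Y_0\in Q^*}\log(1/\pi_A)\bigr]\le\E\bigl[\one_{Y_0\in Q^*}\HH(\pi^0(Y_0))\bigr]+\Delta_Q .
\]
So all cells together contribute $O(W^{-2}\HH(A)+W^{13}\Delta')$. Average over $[a]_x$ and sum over $x$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:drop}}

Assume that $\gamma(J)>\eps/3$.

\emph{Step 1: a passenger determined by the leaf.} We use greedy covering, as in \cite{HK}. In a box tree of depth $J$, repeatedly choose a line that lies in as many remaining leaf boxes as possible, assign it to those leaves, and remove them. Let $s(z)$ be the number of leaves removed in the same round as $z$. This passenger has $\HH(Z\mid p)=\E\log s(Z)$.

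List the leaves whose boxes contain any given line in reverse order of removal. The $i$th one has $s(z)\ge i$, so $\sum1/s(z)\le1+Jg$ over these leaves. By Gibbs' inequality, every passenger has $\HH(Z\mid p)\le\E\log s(Z)+\log(1+Jg)$. We may therefore fix a tree and a passenger $p$ that is a function of $Z$, with
\[
\gamma:=\HH(Z\mid p)/(Jg)\ge\gamma(J)-1/g\ge\eps/4 .
\]
Let $a$ be the slope of $p$. Then $\HH(a)\le Jg$.

\emph{Step 2: two times.} Write $\sigma_d$, $\tau_d$ and $t_d$ for $\sigma_{Z_d}$, $\tau_{Z_d}$ and the midpoint of $I_{Z_d}$. Put $D=40LJ_0$, and let $j\in[0,J-D]$ be a multiple of $J_0$. Let $Z'$ be a conditionally independent copy of $Z$ given $(p,Z_j)$. Put $\Lambda=(Z_{j+D},Z'_{j+D})$, and let $t,t'$ be the midpoints of the intervals of these two nodes. Let $E_j$ be the event $Z_{j+J_0}\ne Z'_{j+J_0}$, which is determined by $\Lambda$.

Fano's inequality gives $\HH(Z_{j+J_0}\mid p,Z_j)\le1+J_0g\,\pr(E_j)$. By the chain rule, the average of $\pr(E_j)$ over $j$ is at least $\eps/5$. Dropping the $j$ with $J-j-D<\eps J/10$, we get
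\begin{equation}\label{eq:fano}
\operatorname*{avg}_j\ \pr(E_j)(J-j-D)\ge c\eps^2J .
\end{equation}
On $E_j$, property (T1) gives
\begin{equation}\label{eq:sep}
R\tau_{j+D}\le\tau_{j+J_0+1}\le|t'-t|\le\tau_j ,
\end{equation}
and likewise for $Z'$. On this event put $b=p(t)/(t'-t)$, so that $a+b=p(t')/(t'-t)$. Apply Lemma~\ref{lem:smooth} to the law of $(a,b)$ given $\Lambda$. Say that $p$ is \emph{deviant} at $x$ if $|a-\alpha(Q_x)|\ge m^{-x-3}$.

We translate the grids on the $a$-axis and on the $b$-axis by independent offsets, uniform in $[0,m^X)$ for a sufficiently large integer $X$. The offsets are the same for all $j$ and independent of everything else. All entropies are conditional on them, and in Steps 3 and 4 expectations include them.

\emph{Step 3: deviant scales are usually smooth.} Put $\kappa_d=\E\,\kappa(p(t_d),R\tau_d\mid Z_d)\in[0,5LJg]$. Let
\[
\kappa^+=\kappa(p(t_j),R\tau_j\mid\Lambda),\qquad \kappa^0=\kappa(p(t),R\tau_{j+D}\mid\Lambda),
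\]
and define $\kappa^1$ like $\kappa^0$, with $Z'$ in place of $Z$. By (K1) and (K2), we always have $\kappa^0,\kappa^1\le e^{1/R}\kappa^+$. On $E_j$, these properties and \eqref{eq:sep} also give
\[
\kappa(b,R\mid\Lambda)\le e^{1/R}\kappa^+,\qquad\kappa(b,1\mid\Lambda)\ge\kappa^0,\qquad\kappa(a+b,1\mid\Lambda)\ge\kappa^1 .
\]
Hence $\one_{E_j}\Delta\le2e^{2/R}\kappa^+-\kappa^0-\kappa^1$. Given either component of $\Lambda$, the other takes at most $m^D$ values. So (K3) yields
\[
\E[\one_{E_j}\Delta]\le2e^{2/R}\kappa_j-2\kappa_{j+D}+10LDg .
\]
The terms $\kappa_j-\kappa_{j+D}$ telescope, so the average of the right side over $j$ is $O(LJg/R+LDg)=O(LJg/R)$. By Lemma~\ref{lem:smooth},
\begin{equation}\label{eq:rough}
\operatorname*{avg}_j\ \E\bigl[\one_{E_j}\#\{x: p\text{ is deviant at $x$, }Q_x\text{ is not smooth}\}\bigr]=O(LJg/W^2)\le J/m .
\end{equation}

\emph{Step 4: many scales are deviant.} Fix a value of $\Lambda$ in $E_j$ and a depth $d$ with $j+D\le d<J$. For a matched pair of children of $Z_d$ with gap $\lambda$, define its scale $x$ by $m^{-x-2}<\lambda\le m^{-x-1}$. By (T3) and \eqref{eq:sep}, two lines from the two boxes differ by at most $2m^{-x-1}$ in both $a$ and $b$. With probability at least $1/2$ over the offsets, they share a cell of scale $x$. In that case one of them is deviant, since their slopes differ by at least $2m^{-x-3}$.

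Let $\pi$ be the law of $Z_{d+1}$ given $(\Lambda,Z_d)$, and let $\nu_d$ be its $\ell^1$-distance from the uniform law on the children. The conditional probability that $p$ is deviant at the scale of the pair containing $Z_{d+1}$ is at least
\[
\frac12\sum_{\text{pairs }\{v',v''\}}\min\{\pi(v'),\pi(v'')\}\ge\frac14-\frac{\nu_d}2 .
\]
The expected relative entropies of these laws from the uniform law add up to $\II(Z;\Lambda\mid Z_{j+D})\le Dg$. So $\sum_d\E\nu_d\le\sqrt{2JDg}\le J/m$, by the Pinsker and Cauchy--Schwarz inequalities.

The gap at depth $d$ lies in $[\sigma_{d+1},2\sigma_d]$. By (T2), each $x$ therefore arises from $O(1/\eps)$ depths along a path. With \eqref{eq:fano}, the expected number of deviant scales on $E_j$, averaged over $j$, is at least $c\eps^3J$. By \eqref{eq:rough}, we can now fix $j$ and the offsets so that
\begin{equation}\label{eq:many}
\E\bigl[\one_{E_j}\#\{x:Q_x\text{ is smooth}\}\bigr]\ge c\eps^3J .
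\end{equation}

\emph{Step 5: smooth scales give better passengers.} Put $X_i=Z_{j+D+iJ_0}$ for $0\le i\le T$, where $X_T=Z$. On $E_j$ define $y_i$ by $m^{-y_i}=\sigma_{X_i}\tau_{X_i}/|t'-t|$. By (T1) and (T2),
\begin{equation}\label{eq:advance}
y_i-y_{i-1}\ge(1+\eps/3)J_0 .
\end{equation}
Every time in $I_{X_i}$ is within $|t'-t|$ of $t$, and $\tau_{X_i}\le|t'-t|$. This has two consequences.
\begin{enumerate}
\item[(a)] If $x\le y_i$, then $\Lambda$, $X_i$ and $[a]_x$ determine $b$ up to $2m^{-x}$. So they leave $O(1)$ values for $[b]_x$. The latter is also true for $i=T$ and every $x$, because $Z$ determines $p$.
\item[(b)] If $i<T$ and $x\ge y_i+L+1$, then every line of the cell $Q_x$ lies in $B_{X_i}$. Indeed, it is within $2\sigma_{X_i}/m$ of $p$ in the norm of that box, and $p\in\frac12B_{X_i}$.
\end{enumerate}

On $E_j$, let $x_1$ be the least scale at which the cell of $p$ is smooth, and let $x_{r+1}$ be the least such scale that is at least $x_r+L$. Let $N$ be the number of scales so chosen, with $N=0$ off $E_j$. By \eqref{eq:many}, $L\,\E N\ge c\eps^3J$.

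Put $\mathcal G_r=Q_{x_r}$ and $\beta_r=[b]_{x_r}$ for $r\le N$. Put $\mathcal G_r=\{p\}$ and $\beta_r=0$ for $r>N$. Given $\Lambda$, the $x_r$ are stopping times for the nested cells, and $\mathcal G_{r+1}$ determines $\mathcal G_r$ and $\beta_r$. Let $\Xi$ record $N$ and the way the sequence $(x_r)$ interleaves with each of $(y_i)$ and $(y_i+L+1)$. It is described by two binary strings of length $N+T+1$, so $\HH(\Xi)=O(\E N+J)$. Write $\HH'$ and $\II'$ for entropy and information conditioned also on $(\Lambda,\Xi)$. Smoothness and the chain rule give
\begin{equation}\label{eq:lower}
\sum_r\HH'(\beta_r\mid\mathcal G_r)\ge(Lg-5)\,\E N-\HH(\Xi).
\end{equation}

For an upper bound, fix the values of $\Lambda$ and $\Xi$ for the moment. For $r\le N$, let $i(r)$ be the least $i$ with $y_i\ge x_r$, or $T$ if there is none. For each $i$, let $r(i)$ be the least $r$ for which $i$ and $x_r$ satisfy the hypothesis of (b), or $N+1$ if there is none. These indices are determined by $\Xi$. By (a),
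\[
\HH'(\beta_r\mid\mathcal G_r)\le\sum_{1\le i\le i(r)}\II'(\beta_r;X_i\mid\mathcal G_r,X_{i-1})+O(1).
\]
For fixed $r$, \eqref{eq:advance} shows that at most $2+(L+1)/((1+\eps/3)J_0)$ terms have $r<r(i)$. Each is at most $J_0g$, so together they are at most $(1-\eps/5)Lg$. For fixed $i$, the chain rule bounds the sum of the terms with $r\ge r(i)$ by
\[
\HH'(X_i\mid X_{i-1},\mathcal G_{r(i)})-\HH'(X_i\mid X_{i-1},p).
\]

Now average over $\Lambda$ and $\Xi$. By (b), a line chosen in $\mathcal G_{r(i)}$ by a fixed rule is a passenger for the subtree of depth $J_0$ below $X_{i-1}$. So the first entropy is at most $\gamma(J_0)J_0g$. The second entropies add up to
\[
\HH'(Z\mid p)\ge\HH(Z\mid p,Z_{j+D})-\HH(\Xi)\ge\gamma Jg-\gamma(J_0)(j+D)g-\HH(\Xi).
\]
Here we used the conditional independence of $Z$ and $Z'$, and the fact that $p$ is a passenger for each of the earlier subtrees of depth $J_0$. Comparing with \eqref{eq:lower},
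\[
\bigl(\eps Lg/5-O(1)\bigr)\,\E N\le(\gamma(J_0)-\gamma)Jg+O(J).
\]
Since $L\,\E N\ge c\eps^3J$ and $\gamma(J)\le\gamma+1/g$, we obtain $\gamma(J)\le\gamma(J_0)-c\eps^4+O(1/g)$. The last term is absorbed by the choice of $g$.\qed

\subsection{Proofs of Theorems \ref{thm:F} and \ref{thm:main}}

Start from $J_0=1$ and apply Proposition~\ref{prop:drop} repeatedly. After $O(\eps^{-4})$ applications we reach a depth $J_1$ with $\gamma(J_1)\le\eps/3$. Each application increases $\log^*\max\{J_0,m\}$ by $O(1)$. Cutting a tree into layers of depth $J_1$ shows that $\gamma(J)\le\gamma(J_1)+J_1/J$, which is less than $\eps/2$ for $J>6J_1/\eps$. By Proposition~\ref{prop:tree},
\[
F(M)\le M^{\eps-\eps^5/100}\quad\text{for all }M\ge M_1:=m^{gJ_1},
\]
and $\log^*M_1\le\log^*M_0+O(\eps^{-4})$.

The standing assumption of Section~\ref{sec:tree} holds for $\eps=1/2$ and $M_0=1$. It takes $O(\eps^{-4})$ rounds of the above improvement to halve $\eps$. Summing a geometric series, $F(M)\le M^\eps$ whenever $\log^*M\ge C\eps^{-8}$. This is Theorem~\ref{thm:F}.

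By Lemma~\ref{lem:shallow} with $w=1$, there are $O(nG(Ck))=O(nF(C^2k^2))$ vertices of rank $k$. Theorem~\ref{thm:main} follows.\qed

\section{The worst distribution}\label{sec:sqrt}

\subsection{Bands and halving edges}

\begin{lemma}\label{lem:G}
For $r\ge8$ and $s\ge1$,
\[
\text{\rm(i)}\ \ G(rs)\le C\,F(Cs^2)\,G(r),\qquad\qquad\text{\rm(ii)}\ \ G(r)\le C\,\eta\bigl(CrG(r)\bigr).
\]
\end{lemma}
\begin{proof}
(i) Take a $w$-band of $n\le rsw$ lines. Cut time greedily into $x$ intervals, each visited by $\lfloor rw\rfloor$ lines, except that the last may have fewer. The case $x=1$ is immediate. If $x\ge2$, Lemma~\ref{lem:visits} gives $xrw=O(nF(x))$. As $F(x)\le\sqrt x$, this implies $x=O(s^2)$. The band has at most $xrw^2G(r)=O(nwF(x)G(r))$ vertices.

(ii) Put $K=G(r)$. We may assume $K\ge2$. Take a band $V$ with ranks $[k,k+w)$ such that $n\le rw$ and $|V|\ge Knw/2$. Then $n\ge w$. It suffices to find, for some $n'=O(rK)$, an arrangement of at most $n'$ lines with $\Omega(Kn')$ vertices of a single rank. Indeed, adding at most $n'$ lines far above or far below turns these vertices into halving edges. If $w\le K$, the given arrangement will do. So let $\pi=K/w<1$.

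The band $[k-w,k+2w)$ has at most $3Knw$ vertices. Cut time into $O(n/w)$ intervals, each with at most $Kw^2$ of them. As in Lemma~\ref{lem:shallow}, only $O(Kw)$ lines visit $V$ during each interval. Keep every line independently with probability $\pi$. On the interval starting at $t_i$, let $\rho$ be the number of kept lines in $\Low_k(t_i)$.

Consider a jump of $\rho$, or the difference between the new rank of a vertex of $V$ and the value of $\rho$ at its time. Each compares the kept lines in two sets whose sizes differ by at most $w$ and whose symmetric difference has size $O(Kw)$. Its expected absolute value is therefore $O(\pi w+\sqrt{\pi Kw})=O(K)$, even if we condition on keeping two given lines.

Given that a vertex of $V$ survives, Markov's inequality now shows that the following two events hold together with probability at least $1/2$. Its rank is within $O(K)$ of $\rho$, and the number of kept lines plus the total variation of $\rho$ is $O(\pi n)$. By Lemma~\ref{lem:steep}, some arrangement of $O(\pi n)$ lines has at least $\pi^2|V|/2\ge K^2\pi n/4$ vertices in $O(K)$ ranks. One of these ranks is as required, since $\pi n\le rK$.
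\end{proof}

\subsection{Proof of Theorem \ref{thm:sqrt}}

\emph{Upper bound.} Let $T$ be the measure of the halfplane below the line through two random points, and put $f_j(T)=\binom{n-2}jT^j(1-T)^{n-2-j}$. As in \cite{BS,LR}, the expected number of vertices of rank $j$ is $\binom n2\E f_j(T)$. For $0\le i\le\sqrt k/2$,
\[
\binom{n-2}{k+i}\binom{n-2}{k-i}\binom{n-2}k^{-2}\ge(1-i/k)^{2i}\ge\frac12 .
\]
So $f_{k+i}+f_{k-i}\ge2\sqrt{f_{k+i}f_{k-i}}\ge f_k$ for every $T$. Average over $i$ and apply Lemma~\ref{lem:shallow} to the band of ranks within $\sqrt k/2$ of $k$. This gives
\[
E_P(k,n)=O(nK),\qquad K=G(C\sqrt k).
\]
Put $r=\sqrt k/(C'K)$ for a large constant $C'$. By Theorem~\ref{thm:F}, $K=k^{o(1)}$, so $r\ge8$ for large $k$. Both parts of Lemma~\ref{lem:G} now apply, and
\[
K\le C\,F(CK^2)\,G(r)\le C\,F(CK^2)\,\eta(\sqrt k).
\]
Since $F(M)=M^{o(1)}$ and $\eta(\sqrt k)\to\infty$, we conclude that $E_P(k,n)\le n\,\eta(\sqrt k)^{1+o(1)}$.

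\emph{Lower bound.} We combine the replication of \cite{EW} with the replacement of points by clusters, as in \cite{BS}. Take $r\le\sqrt k$ points with $r\eta(\sqrt k)$ halving edges, and put $\tau=k/(n-2)\le1/2$. Place $\lfloor1/(2\tau)\rfloor$ tiny affine copies of this set at distinct points of a circle. Flatten them so that all lines spanned by one copy are nearly tangent to the circle, and have the center and all other copies on their inner side. Spread mass $2\tau/r$ uniformly on a very small disc around each point of each copy. Put the remaining mass on a small disc around the center.

Choose random points in the two discs of a halving edge of a copy. As the radii tend to zero, the fractions $U,U'$ of these discs on the outer side of their line converge in law to independent uniform variables on $[0,1]$. The outer side has mass $T=\tau+2\tau(U+U'-1)/r$. So $|T-\tau|\le\tau/(2\sqrt k)$ with probability $\Omega(r/\sqrt k)$. For such $T$, Stirling's formula gives $f_k(T)=\Omega(1/\sqrt k)$. Summing over the copies and their halving edges,
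\[
E_P(k,n)\ge c\,n^2\cdot\frac1\tau\cdot r\eta(\sqrt k)\cdot\frac{\tau^2}{r^2}\cdot\frac r{\sqrt k}\cdot\frac1{\sqrt k}\ge c\,n\,\eta(\sqrt k).
\]
This completes the proof.\qed

\section{Conclusion and open questions}

Theorem~\ref{thm:sqrt} reduces the probabilistic problem to the deterministic one. We have not determined the order of magnitude of either.
\begin{itemize}
\item \textbf{The true rate.} The exponent in Theorem~\ref{thm:main} tends to zero very slowly, and the bound is far above T\'oth's construction. We did not optimize the constant $1/8$. The iterated logarithm arises because the depth in Proposition~\ref{prop:drop} is exponential in $J_0g$. Can it be replaced by a fixed number of logarithms?
\item \textbf{A constant-factor square-root law.} Is $\sup_PE_P(k,n)=\Theta(n\,\eta(\sqrt k))$? This would follow from $G(r)=O(\eta(r))$.
\end{itemize}

\end{document}
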